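\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Hom}{\mathcal{H}}
\newcommand{\Ind}{\mathbf{1}}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\newcommand{\re}{\operatorname{Re}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{On the local laws that characterize Lebesgue spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Jordan--von Neumann theorem is extended to all exponents $1<p<\infty$: whether a Banach space is an $L^p$ space is decided by its pairs of vectors, and by its operators of rank two. A single first-order sentence is shown to define the Lebesgue spaces among all Banach spaces.
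\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

This paper belongs to two lines of research. The first seeks to recognize the classical Banach spaces from the geometry of their norms \cite{JvN,Bohnenblust,Kakutani,LP}. The second uses logic and computability to measure how hard such recognition is \cite{Henson,BMM,CDDK}. In both, the model result is the theorem of Jordan and von Neumann \cite{JvN}: a Banach space is a Hilbert space as soon as each \emph{pair} of its vectors obeys the parallelogram law.

We prove that pairs of vectors also suffice to recognize $L^p$ spaces for every $1<p<\infty$. (By an \emph{$L^p$ space} we mean a Banach space that is isometrically isomorphic to $L^p(\Omega)$ for some measure space $\Omega$. A \emph{Lebesgue space} is an $L^p$ space for some $1\le p<\infty$. Scalars may be real or complex, and separability is never assumed.)

\subsection{Local laws in Banach space geometry}
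Bohnenblust \cite{Bohnenblust} and Kakutani \cite{Kakutani} characterized Lebesgue spaces among Banach lattices. When no order is given, it must be recovered from the norm. One way to do this is through $L^p$-projections \cite{Sullivan,CohenSullivan,Behrends}, which are global objects. Another is due to Lindenstrauss and Pe{\l}czy\'nski \cite{LP}; see also \cite{Tzafriri}. They showed that a space is an $L^p$ space if \emph{every finite-dimensional} subspace lies in an almost isometric copy of some $\ell^p_n$. Equivalently, when $1<p<\infty$, every operator of finite rank into the space factors through an $L^p$ space with arbitrarily small loss of norm; cf.\ \cite{Kwapien}.

These last conditions involve subspaces of unbounded dimension. Conditions on a bounded number of vectors are known for $p=2$, and also at the ends of the scale, where intersection properties of balls characterize $L^1$ spaces and their preduals \cite{LindenstraussMem,Lima}. We know of no earlier condition of this kind for any other exponent. It cannot consist only of norm identities or inequalities, such as those studied in \cite{Reznick}. These pass to subspaces, and $L^p[0,1]$ contains the Euclidean plane.

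\subsection{Local laws in logic and computable analysis}
Henson \cite{Henson} showed that the class of $L^p$ spaces is axiomatizable in the logic of Banach spaces. Explicit axioms appear in \cite{Sipos}; see also \cite{Raynaud}. They form an infinite scheme with an unbounded number of variables.

Brown, McNicholl, and Melnikov \cite{BMM} proved that the index set of the $L^p$ spaces is $\Pi^0_2$-complete for each computable $p$, and that the index set of all Lebesgue spaces is $\Pi^0_3$. Related results on Borel complexity and on computable presentability are in \cite{CDDK,XieZhao}. The test in \cite{BMM} is the success of an infinite construction that decomposes the whole space. Its authors ask whether Lebesgue spaces can be recognized by a local law comparable to the parallelogram law, for instance by a first-order sentence. We answer this question.

\subsection{The results}
Fix $p$. Following \cite{BMM}, call vectors $x,y$ of a Banach space \emph{formally disjoint}, and write $x\perp y$, if
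\[
\norm{rx+sy}^p=|r|^p\norm{x}^p+|s|^p\norm{y}^p\quad\text{for all scalars } r,s.
\]
Call $u$ a \emph{component} of $x$ if $u\perp x-u$. Let us say that $u$ \emph{shortens} $y$ if $\norm{y+su}<\norm{y}$ for some scalar $s$. Consider the following laws for a pair $x,y$.

\medskip
\noindent\textbf{Clarkson's law.} The quantity $\norm{x+y}^p+\norm{x-y}^p-2\norm{x}^p-2\norm{y}^p$ is $\geq0$ if $p\ge2$, and is $\le0$ if $p\le2$.

\smallskip
\noindent\textbf{The overlap law.} If $x$ and $y$ are not formally disjoint, then some component of $x$ shortens $y$, and $y$ shortens some component of $x$.

\begin{maintheorem}\label{mthm:law}
Suppose $1<p<\infty$. A Banach space is an $L^p$ space if and only if every pair of its vectors obeys Clarkson's law and the overlap law.
\end{maintheorem}

When $p=2$, Clarkson's law is the parallelogram law. For other $p$, the laws do not say that formal disjointness is additive, or that two components of a vector are compatible. These facts come out of the proof.

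Our central result reduces the classical finite-dimensional characterizations to dimension two. For an operator $T$, let $\gamma_p(T)$ denote the infimum of $\norm{a}\norm{b}$ over all factorizations $T=ba$ through an $L^p$ space.

\begin{maintheorem}\label{mthm:two}
Suppose $1<p<\infty$. The following are equivalent for a Banach space $\B$.
\begin{enumerate}
\item\label{two:Lp} $\B$ is an $L^p$ space.
\item\label{two:pave} For all $x,y\in\B$ and $\epsilon>0$, both $x$ and $y$ are within $\epsilon$ of some subspace of $\B$ that is $(1+\epsilon)$-isomorphic to $\ell^p_n$ for some $n$.
\item\label{two:both} $\gamma_p(T)=\norm{T}$ for every operator $T$ of rank at most two into $\B$, and for every such operator out of $\B$.
\end{enumerate}
If $p\notin\{4,6,8,\ldots\}$, then these are also equivalent to:
\begin{enumerate}
\setcounter{enumi}{3}
\item\label{two:into} $\gamma_p(T)=\norm{T}$ for every operator $T$ of rank at most two into $\B$.
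\end{enumerate}
\end{maintheorem}

The number two is optimal, since every Banach space satisfies the one-dimensional versions of these conditions. The restriction $p>1$ is needed as well: conditions (\ref{two:pave}) and (\ref{two:into}) do not characterize real $L^1$ spaces (Proposition \ref{prop:gurarii}).

Condition (\ref{two:into}) is the hardest to use. It supplies only contractions from $L^p$ spaces into $\B$, and so it does not visibly provide even one formally disjoint pair. We use these contractions to move a vector of $\B$ in small steps. The motion simulates a transport of the distribution of the ``ratio'' $y/x$, and it ends at a multiple of an exact component of $x$.

Next, we eliminate the exponent and include $p=1$.

\begin{maintheorem}\label{mthm:sentence}
There is a first-order sentence in the language of normed spaces that holds in a Banach space if and only if it is a Lebesgue space.
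\end{maintheorem}

The sentence is written out in Section \ref{sec:sentence}. In Section \ref{sec:metric} we discard the linear structure too, and show that four points, but not three, suffice to recognize $L^p$ spaces among complete metric spaces.

\section{Background}\label{sec:back}

\subsection{Background from functional analysis}
The field of scalars, $\R$ or $\C$, is denoted by $\F$. When $1<p<\infty$, we write $q=p/(p-1)$. We use the following classical theorems.

\begin{theorem}[Clarkson \cite{Clarkson}, Lamperti \cite{Lamperti}]\label{thm:clarkson}
Suppose $1\le p<\infty$. Every pair $f,g\in L^p(\Omega)$ obeys Clarkson's law. If $p\neq2$, then $f\perp g$ if and only if $fg=0$ almost everywhere.
\end{theorem}

\begin{theorem}[\cite{Ando,Tzafriri,BernauLacey}]\label{thm:ando}
If $1<p<\infty$, then the range of a contractive projection on an $L^p$ space is an $L^p$ space.
\end{theorem}

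\begin{theorem}[Plotkin \cite{Plotkin}, Rudin \cite{Rudin}]\label{thm:PR}
Suppose $p>1$ is not an even integer. Let $\mu,\mu'$ be finite positive Borel measures on $\F$ with finite $p$-th moments. If $\int|1+s\xi|^p\,d\mu(\xi)=\int|1+s\xi|^p\,d\mu'(\xi)$ for all $s\in\F$, then $\mu=\mu'$.
\end{theorem}

\begin{theorem}[Bohnenblust \cite{Bohnenblust}]\label{thm:bohnenblust}
Suppose $\nu:[0,\infty)^2\to[0,\infty)$ is positively homogeneous, symmetric, associative, and nondecreasing in each variable, and that $\nu(0,1)=1$. Then either $\nu=\max$, or $\nu(r,s)=(r^p+s^p)^{1/p}$ for some $0<p<\infty$.
\end{theorem}

\subsection{Background from model theory}
The \emph{language of normed spaces} is the two-sorted first-order language of \cite{SAH}. One sort is the ordered field of real numbers and the other consists of vectors. There are symbols for the vector space operations and the norm. If $\F=\C$, we add a symbol for multiplication by $i$ and treat complex scalars as pairs of reals.

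Fix a nonprincipal ultrafilter $\U$ on the positive integers. All ultraproducts are Banach space ultraproducts with respect to $\U$, and $\B_\U$ denotes the ultrapower of $\B$. An ultraproduct of $L^p$ spaces is an $L^p$ space \cite{Heinrich}. We need two more standard facts.

\begin{lemma}\label{lm:ultra}
\begin{enumerate}
\item\label{ultra:root} If $1<p<\infty$ and $\B_\U$ is an $L^p$ space, then so is $\B$.
\item\label{ultra:sat} Let $x,y$ be vectors and $\{w_m\}_m$ a bounded sequence in an ultraproduct. Then the ultraproduct contains a vector $w$ such that, along some subsequence, $\norm{rx+sy+tw_m}\to\norm{rx+sy+tw}$ for all scalars $r,s,t$.
\end{enumerate}
\end{lemma}

\begin{proof}
(\ref{ultra:root}): $\B$ is reflexive, since it is a subspace of $\B_\U$. Taking weak limits along $\U$ projects $\B_\U$ contractively onto $\B$. Apply Theorem \ref{thm:ando}.

(\ref{ultra:sat}): Let $S=\{(r,s,t):|r|+|s|+|t|\le1\}$. After passing to a subsequence, there is a function $N$ on $S$ that is uniformly within $1/m$ of $\norm{rx+sy+tw_m}$ for each $m$. Choose uniformly bounded representatives $(x_i)$, $(y_i)$, $(w_{m,i})_i$. Let $A_m$ be the set of all $i\ge m$ for which $\norm{rx_i+sy_i+tw_{m,i}}$ is uniformly within $2/m$ of $N$. Then $A_m\in\U$. Let $m(i)$ be the largest $m$ with $i\in A_m$, or $1$ if there is none. The sequence $(w_{m(i),i})_i$ represents the required vector.
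\end{proof}

\section{Preliminaries}\label{sec:prelim}

\subsection{Formal disjointness}
Let $x^\perp=\{w:w\perp x\}$. This set is closed, and it is closed under scalar multiplication. Let $C(x)$ denote the closed linear span of the components of $x$. Note that $0$ and $x$ are components of $x$, and that $x\perp x$ only if $x=0$.

The next proposition isolates what must be extracted from our laws. Its proof is a familiar construction from the theory of $L^p$-projections \cite{CohenSullivan,Behrends}.

\begin{proposition}\label{prop:structure}
Suppose $1\le p<\infty$, and suppose every vector $x$ of a Banach space $\B$ satisfies the following.
\begin{itemize}
\item[(a)] $x^\perp$ is closed under addition.
\item[(b)] $x^\perp\subseteq u^\perp$ for every component $u$ of $x$.
\item[(c)] $C(x)+x^\perp$ is dense in $\B$.
\end{itemize}
Then $\B$ is an $L^p$ space.
\end{proposition}

\begin{proof}
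By (a) and induction, $\norm{\sum_js_jz_j}^p=\sum_j|s_j|^p\norm{z_j}^p$ whenever $z_1,\ldots,z_n$ are pairwise formally disjoint. If $w\perp x$, then $C(x)\subseteq w^\perp$ by (a) and (b). So, by (c),
\[
\B=C(x)\oplus_p x^\perp .
\]
Let $P_x$ denote the projection onto $C(x)$ with kernel $x^\perp$. Then $P_xy$ is a component of $y$ for every $y$.

We first show that $C(x)$ is an $L^p$ space when $x\ne0$. A \emph{partition} of $x$ is a finite set of nonzero, pairwise formally disjoint vectors whose sum is $x$. By (a), its members are components of $x$. Say that $\pi'$ \emph{refines} $\pi$ if each member of $\pi$ is the sum of a subset of $\pi'$. By linear independence, each member of $\pi'$ then occurs in exactly one of these sums, and so there is a natural surjection $\pi'\to\pi$.

Let $\pi$ be a partition of $x$ and let $u$ be a component of $x$. Replace each $z\in\pi$ by the nonzero vectors among $P_uz$ and $z-P_uz$. By two applications of (b), the result is a partition $\pi'$, and it refines $\pi$. Moreover, $u=P_ux=\sum_{z\in\pi}P_uz$ is the sum of a subset of $\pi'$. It follows that the partitions of $x$ are directed by refinement, and that their spans have dense union in $C(x)$.

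Give each member $z$ of a partition the mass $\norm{z}^p$. These measures are consistent, so they define a Radon measure on the inverse limit $\Omega$ of the partitions. Sending $z$ to the indicator function of its cylinder set defines an isometric isomorphism of $C(x)$ onto $L^p(\Omega)$.

Now let $\{x_i\}_{i\in I}$ be a maximal family of nonzero, pairwise formally disjoint vectors. If $i\neq j$, then $C(x_i)\subseteq x_j^\perp$. Hence, for $y\in\B$ and finite $F\subseteq I$, the vectors $P_{x_i}y$ ($i\in F$) and $y-\sum_{i\in F}P_{x_i}y$ are pairwise formally disjoint. Thus $\sum_i\norm{P_{x_i}y}^p\le\norm{y}^p$, and $\sum_iP_{x_i}y$ converges. The vector $y-\sum_iP_{x_i}y$ is formally disjoint from every $x_i$, so it is zero. Therefore $\B$ is the $L^p$-sum of the spaces $C(x_i)$.
\end{proof}

The following computation will be used twice.

\begin{lemma}\label{lm:halfplane}
Suppose $1<p<\infty$, and let $f,g\in L^p(\Omega)$ with $fg\ne0$. After $g$ is multiplied by a suitable unimodular scalar, the set
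\[
A=\{f\neq0\ \text{and}\ \re(g/f)>0\}
\]
is not null. Whenever $A$ is not null, all sufficiently small $t>0$ satisfy
\[
\norm{g-t\Ind_Af}<\norm{g}\qquad\text{and}\qquad\norm{\Ind_Af-tg}<\norm{\Ind_Af}.
\]
\end{lemma}

\begin{proof}
One of the scalars $\pm1,\pm i$ will do. The derivatives at $t=0$ of $\norm{g-t\Ind_Af}^p$ and $\norm{\Ind_Af-tg}^p$ are $-p\int_A|g|^p\re(f/g)$ and $-p\int_A|f|^p\re(g/f)$. Both are negative.
\end{proof}

\subsection{Mates}
Suppose $1<p<\infty$. Call $\phi\in\B^*$ a \emph{mate} of $x\in\B$ if $\phi(x)=\norm{x}^p=\norm{\phi}^q$. Every vector has a mate. Since mates are the subgradients of $\norm{\cdot}^p/p$, a functional $\phi$ is a mate of $x$ if and only if
\begin{equation}\label{eq:mate}
\norm{x+h}^p\ge\norm{x}^p+p\re\phi(h)\quad\text{for all }h\in\B.
\end{equation}
In particular, if $y$ shortens $x$, then $\phi(y)\neq0$ for every mate $\phi$ of $x$. If $\phi$ is a mate of $x$, then $s^*\phi$ is a mate of $sx$, where $s^*=|s|^{p-2}\overline{s}$ and $0^*=0$. The map $s\mapsto s^*$ is a bijection of $\F$, and $|s^*|^q=|s|^p$.

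In $\B^*$, all of our notions are taken with respect to the exponent $q$. So if $\B$ is reflexive, then $\phi$ is a mate of $x$ exactly when $x$ is a mate of $\phi$.

\section{A local law for Lebesgue spaces with known exponent}\label{sec:law}

In this section we prove Main Theorem \ref{mthm:law}. We work with the following consequence of the overlap law, because it passes to dual spaces.

\begin{definition}
$\B$ has the \emph{weak overlap property} if, whenever $x\not\perp y$ and $\chi$ is a mate of $y$, there are components $u,u'$ of $x$ and a mate $\phi$ of $u$ such that $\phi(y)\ne0$ and $\chi(u')\neq0$.
\end{definition}

\begin{theorem}\label{thm:weak}
Suppose $1<p<\infty$. If $\B$ obeys Clarkson's law and has the weak overlap property, then $\B$ is an $L^p$ space.
\end{theorem}

We first show that Clarkson's law makes mates additive on formally disjoint pairs.

\begin{lemma}\label{lm:additive}
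Suppose $1<p<\infty$, $p\ne2$, and $\B$ obeys Clarkson's law.
\begin{enumerate}
\item\label{add:dual} $\B$ is reflexive. If $p<2$, then $\B^*$ obeys Clarkson's law and each $x\in\B$ has a unique mate $Jx$.
\item\label{add:sum} If $u\perp v$, and if $\phi,\psi$ are mates of $u,v$ respectively, then $\phi(v)=\psi(u)=0$, $\phi+\psi$ is a mate of $u+v$, and $\phi\perp\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(\ref{add:dual}): If $p>2$, then Clarkson's law for the pair $(x+y)/2$, $(x-y)/2$ shows that $\B$ is uniformly convex. If $p<2$, then the law says that $H(x,y)=(x+y,x-y)$ has norm at most $2^{1/p}$ on $\B\oplus_p\B$. So the same is true of $H$ on $\B^*\oplus_q\B^*$. Since $H^2=2I$, it follows that $\norm{Hz}^q\ge2\norm{z}^q$ on that space. This is Clarkson's law for $\B^*$. Thus $\B^*$ is uniformly convex, and $\B$ is reflexive and smooth.

(\ref{add:sum}): By (\ref{eq:mate}), $p\re(s\phi(v))\le|s|^p\norm{v}^p$ for all $s$. So $\phi(v)=0$, and likewise $\psi(u)=0$. Recall that $\norm{u\pm v}^p=\norm{u}^p+\norm{v}^p$.

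If $p>2$, then Clarkson's law and (\ref{eq:mate}) give
\begin{align*}
\norm{u+v+h}^p&\ge2\norm{u+h/2}^p+2\norm{v+h/2}^p-\norm{u-v}^p\\
&\ge\norm{u+v}^p+p\re(\phi+\psi)(h).
\end{align*}
So $\phi+\psi$ is a mate of $u+v$. If $p<2$, then they give
\begin{align*}
2\norm{u+h}^p&\ge\norm{u+v+h}^p+\norm{u-v+h}^p-2\norm{v}^p\\
&\ge2\norm{u}^p+p\re\bigl(J(u+v)+J(u-v)\bigr)(h).
\end{align*}
So $J(u+v)+J(u-v)=2Ju$. Exchanging $u$ and $v$, we get $J(u+v)-J(u-v)=2Jv$. Hence $J(u+v)=Ju+Jv$.

In either case, we may apply this to $ru$ and $sv$. We obtain $\norm{r^*\phi+s^*\psi}^q=\norm{ru+sv}^p=|r^*|^q\norm{\phi}^q+|s^*|^q\norm{\psi}^q$. Thus $\phi\perp\psi$.
\end{proof}

Let us say that $x$ is \emph{flat along} $w$ if there is a constant $K$ such that
\begin{equation}\label{eq:flat}
\norm{x+sw}^p\le\norm{x}^p+K|s|^p\quad\text{for all scalars } s.
\end{equation}
If $x\perp w$, then $x$ is flat along $w$. The advantage of flatness is that it is additive in $w$, because $x+s(w+w')$ is the midpoint of $x+2sw$ and $x+2sw'$. In function spaces, the second-order behavior of the norm is a known means of detecting disjointness; see \cite{LRG,Raynaud}. Here we use it before any lattice structure is available.

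\begin{lemma}\label{lm:flat}
Suppose $p>2$ and $\B$ obeys Clarkson's law. If $x$ is flat along $w$, and if $u$ is a component of $x$, then every mate of $u$ vanishes at $w$, and $u$ is flat along $w$.
\end{lemma}

\begin{proof}
Let $v=x-u$. The case $u=0$ is trivial, and the case $v=0$ follows from (\ref{eq:mate}) and (\ref{eq:flat}). So suppose $u,v\neq0$, and let $\phi,\psi$ be mates of $u,v$. Since $\phi\perp\psi$, duality gives
\[
\frac{|\phi(z)|^p}{\norm{\phi}^p}+\frac{|\psi(z)|^p}{\norm{\psi}^p}\le\norm{z}^p\quad\text{for all } z\in\B.
\]
Put $\lambda=\phi(w)/\norm{u}^p$ and $\mu=\psi(w)/\norm{v}^p$. With $z=x+sw$, we get
\[
\norm{u}^p|1+s\lambda|^p+\norm{v}^p|1+s\mu|^p\le\norm{u}^p+\norm{v}^p+K|s|^p.
\]
Average this over $\pm s$, and use $\frac12(|1+\zeta|^p+|1-\zeta|^p)\ge(1+|\zeta|^2)^{p/2}\ge1+|\zeta|^2$. The result is
\[
|s|^2\left(\norm{u}^p|\lambda|^2+\norm{v}^p|\mu|^2\right)\le K|s|^p.
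\]
Since $p>2$, letting $s\to0$ shows that $\phi(w)=\psi(w)=0$.

In particular, $\norm{v+sw}\ge\norm{v}$ for all $s$. By Clarkson's law,
\[
2\norm{u+sw}^p+2\norm{v+sw}^p\le\norm{x+2sw}^p+\norm{u-v}^p\le2\norm{u}^p+2\norm{v}^p+2^pK|s|^p.
\]
Hence $\norm{u+sw}^p\le\norm{u}^p+2^{p-1}K|s|^p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weak}]
The case $p=2$ is the theorem of Jordan and von Neumann.

Suppose $p>2$. If $x$ is flat along $w$, then by Lemma \ref{lm:flat} every mate of every component of $x$ vanishes at $w$. So $x\perp w$ by the weak overlap property. Thus flatness coincides with formal disjointness. Condition (a) of Proposition \ref{prop:structure} now holds because flatness is additive, and condition (b) holds by Lemma \ref{lm:flat}.

To verify (c), suppose $\chi\in\B^*$ vanishes on $C(x)+x^\perp$. By reflexivity, $\chi$ is a mate of some vector $y$. Since $\chi$ vanishes on all components of $x$, the weak overlap property gives $y\in x^\perp$. Hence $\norm{\chi}^q=\chi(y)=0$. So (c) holds, and $\B$ is an $L^p$ space.

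Finally, suppose $p<2$. By Lemma \ref{lm:additive} and the previous case, it suffices to show that $\B^*$ has the weak overlap property; for then $\B^*$ is an $L^q$ space, and $\B=\B^{**}$ is an $L^p$ space. Suppose $\phi,\chi\in\B^*$ are not formally disjoint, and let $y\in\B$ be a mate of $\chi$. Then $\chi=Jy$. Choose $x$ with $Jx=\phi$. By Lemma \ref{lm:additive}, $x\not\perp y$. So $x$ has components $u,u'$ such that $(Ju)(y)\neq0$ and $\chi(u')\neq0$. By Lemma \ref{lm:additive} again, $Ju$ and $Ju'$ are components of $\phi$. The mate $u'$ of $Ju'$ does not vanish at $\chi$, and $y$ does not vanish at $Ju$. This is what is required.
\end{proof}

\begin{proof}[Proof of Main Theorem \ref{mthm:law}]
An $L^p$ space obeys Clarkson's law by Theorem \ref{thm:clarkson}. It obeys the overlap law by Lemma \ref{lm:halfplane}, since $\Ind_Af$ is a component of $f$. Conversely, by (\ref{eq:mate}), the overlap law implies the weak overlap property. So Theorem \ref{thm:weak} applies.
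\end{proof}

\section{Operators of rank two}\label{sec:two}

We now turn to Main Theorem \ref{mthm:two}. Most of the work goes into Theorem \ref{thm:models} below.

\begin{definition}
A \emph{model} of a pair $x,y\in\B$ is a triple $(f,g,b)$, where $f,g$ belong to a space $L^p(\Omega)$ and $b:L^p(\Omega)\to\B$ is a linear contraction, such that $bf=x$, $bg=y$, and $\norm{rf+sg}=\norm{rx+sy}$ for all scalars $r,s$.
\end{definition}

\begin{theorem}\label{thm:models}
Suppose $p>1$ is not an even integer. If $\B$ is an ultraproduct in which every pair of vectors has a model, then $\B$ is an $L^p$ space.
\end{theorem}

Until this theorem is proved, $p$ is as in its statement. For $k\in\{0,1\}$, let $\Hom^k$ be the space of all $\theta:\F^2\to\R$ that are of class $C^k$ away from the origin and satisfy $\theta(\lambda z)=|\lambda|^p\theta(z)$ for all $\lambda\in\F$. Give $\Hom^k$ the $C^k$ norm of the restriction to the Euclidean unit sphere. (Differentiability is always meant in the real sense.) Let $\D$ be the real linear span of the functions $(\alpha,\beta)\mapsto|r\alpha+s\beta|^p$, where $r,s\in\F$. Since $p>1$, $\D\subseteq\Hom^1$.

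\begin{lemma}\label{lm:dense}
$\D$ is dense in $\Hom^0$ and in $\Hom^1$.
\end{lemma}

\begin{proof}
The group $G$ of Euclidean linear isometries of $\F^2$ preserves $\D$. We may identify $\Hom^0$ with the space of continuous real functions on the projective line. Suppose a signed measure $\mu$ on this line annihilates $\D$. After applying an element of $G$, we may assume that the point $\alpha=0$ is not an atom of $\mu$. In the coordinate $\xi=\beta/\alpha$, Theorem \ref{thm:PR} applies to the two measures $(1+|\xi|^2)^{-p/2}\mu^{\pm}$. So $\mu=0$, and $\D$ is dense in $\Hom^0$.

For a smooth function $\kappa$ on $G$, let $T_\kappa\theta=\int_G\kappa(R)\,(\theta\circ R)\,dR$. Since $G$ is transitive on the sphere, $T_\kappa$ maps $\Hom^0$ boundedly into $\Hom^1$. If $\theta\in\Hom^1$, then $R\mapsto\theta\circ R$ is continuous into $\Hom^1$. So $T_\kappa$ maps $\D$, and hence all of $\Hom^0$, into the closure of $\D$ in $\Hom^1$. As $\kappa$ runs through an approximate identity, $T_\kappa\theta\to\theta$ in $\Hom^1$ for each $\theta\in\Hom^1$.
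\end{proof}

Call $\psi:\F^2\to\F$ \emph{admissible} if it is smooth away from the origin, $\psi(\lambda z)=\lambda\psi(z)$ for all $\lambda\in\F$, and there is a $c>0$ such that
\[
\re\Bigl[\bigl(\psi(\alpha,\beta)-\psi(\alpha,\beta')\bigr)\overline{(\beta-\beta')}\Bigr]\ge c|\beta-\beta'|^2
\quad\text{for all }\alpha,\beta,\beta'.
\]
The next lemma says that $\B$ contains good substitutes for the nonlinear expression $\psi(x,y)$. The obvious candidate $b(\psi(f,g))$ will not do, because $b$ may decrease norms. Instead we follow the displacement interpolation \cite{McCann} from $g$ to $\psi(f,g)$ by an Euler scheme, and we choose a new model at every step.

\begin{lemma}\label{lm:transport}
Suppose every pair of vectors of $\B$ has a model. Let $(f,g,b)$ be a model of $x,y$, and let $\psi$ be admissible. Then there is a bounded sequence $\{w_n\}_n$ in $\B$ such that
\[
\lim_n\norm{rx+sw_n}=\norm{rf+s\psi(f,g)}\quad\text{for all scalars } r,s,
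\]
and $\limsup_n\norm{w_n-y}\le\norm{\psi(f,g)-g}$.
\end{lemma}

\begin{proof}
For $w\in\B$ and $\theta\in\Hom^0$, let $\theta[w]=\int\theta(f',g')$, where $(f',g',b')$ is a model of $x,w$. Then $|\theta[w]|\le\norm{\theta}_{\Hom^0}(\norm{x}+\norm{w})^p$. If $\theta=|r\alpha+s\beta|^p$, then $\theta[w]=\norm{rx+sw}^p$. So, by Lemma \ref{lm:dense}, $\theta[w]$ never depends on the choice of model.

\emph{The flow.} For $0\le t\le1$, let
\[
\Psi_t(\alpha,\beta)=\bigl(\alpha,\ (1-t)\beta+t\psi(\alpha,\beta)\bigr).
\]
For fixed $\alpha$, the second coordinate is a continuous and strongly monotone function of $\beta$, and so it is a bijection of $\F$. Strong monotonicity also makes the derivative of $\Psi_t$ invertible away from the origin. Thus $\Psi_t$ is a homogeneous diffeomorphism of $\F^2\setminus\{0\}$, and its inverse is jointly smooth in $t$ and the point. Define $V_t:\F^2\to\F$ by
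\[
V_t(\Psi_t(\alpha,\beta))=\psi(\alpha,\beta)-\beta.
\]
Then $V_t$ is homogeneous, and $|V_t(\alpha,\beta)|\le K(|\alpha|+|\beta|)$ for a constant $K$. For $\theta\in\Hom^1$, let
\[
(L_t\theta)(\alpha,\beta)=\frac{d}{d\tau}\Big|_{\tau=0}\theta\bigl(\alpha,\beta+\tau V_t(\alpha,\beta)\bigr)\qquad(\tau\in\R).
\]
The operators $L_t:\Hom^1\to\Hom^0$ are uniformly bounded.

\emph{The scheme.} Fix $n$, and put $t_k=k/n$ and $y_0=y$. Given $y_k$ with $k<n$, choose a model $(f_k,g_k,b_k)$ of $x,y_k$, and let
\[
v_k=V_{t_k}(f_k,g_k),\qquad y_{k+1}=y_k+\tfrac1n b_kv_k.
\]
Let $w_n=y_n$. Since $\norm{v_k}\le K(\norm{x}+\norm{y_k})$, the norms of all $y_k$ and $v_k$ are bounded independently of $k$ and $n$. All error terms below are uniform in $k$.

\emph{One step.} We claim that for each fixed $\theta\in\D$,
\begin{equation}\label{eq:step}
\theta[y_{k+1}]=\theta[y_k]+\tfrac1n(L_{t_k}\theta)[y_k]+o(1/n).
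\end{equation}
We may assume $\theta=|r\alpha+s\beta|^p$. For real $\tau$, let
\[
P(\tau)=\norm{rx+s(y_k+\tau b_kv_k)}^p,\qquad Q(\tau)=\norm{rf_k+s(g_k+\tau v_k)}^p.
\]
By the definition of a model, $P\le Q$ and $P(0)=Q(0)$. Since $P$ is convex,
\[
2Q(0)-Q(-\tau)\le2P(0)-P(-\tau)\le P(\tau)\le Q(\tau).
\]
The function $Q$ is computed in an $L^p$ space. So, for $|\tau|\le1$,
\[
Q(\tau)=Q(0)+\tau(L_{t_k}\theta)[y_k]+O\bigl(|\tau|^{\min\{p,2\}}\bigr).
\]
Hence $P$ has the same expansion, and (\ref{eq:step}) follows by taking $\tau=1/n$.

\emph{All steps.} We next claim that for each $\sigma\in\Hom^0$,
\begin{equation}\label{eq:conserve}
\lim_{n}\ \max_{k\le n}\left|(\sigma\circ\Psi_{t_k}^{-1})[y_k]-\sigma[y]\right|=0.
\end{equation}
Composition with $\Psi_t^{-1}$ is bounded on $\Hom^0$, uniformly in $t$. So we may assume $\sigma$ is smooth away from the origin. Then $\theta_t=\sigma\circ\Psi_t^{-1}$ is a $C^1$ path in $\Hom^1$. Differentiating $\theta_t\circ\Psi_t=\sigma$ in $t$ gives $\dot\theta_t+L_t\theta_t=0$.

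Let $\delta>0$. By Lemma \ref{lm:dense}, there is a finite sum $\rho_t=\sum_jc_j(t)\theta^j$, with $\theta^j\in\D$ and $c_j\in C^1[0,1]$, such that $\rho_t-\theta_t$ and $\dot\rho_t-\dot\theta_t$ have norm less than $\delta$ in $\Hom^1$ for all $t$. (Approximate $\theta_0$, approximate $\dot\theta_t$ by means of a partition of unity in $t$, and integrate.) By (\ref{eq:step}),
\[
\rho_{t_{k+1}}[y_{k+1}]-\rho_{t_k}[y_k]=\tfrac1n\bigl(\dot\rho_{t_k}+L_{t_k}\rho_{t_k}\bigr)[y_k]+o(1/n)=O(\delta)/n+o(1/n),
\]
where the constant in $O(\delta)$ does not depend on $\delta$ or $n$. Summing over $k$ shows that the maximum in (\ref{eq:conserve}) is $O(\delta)+o(1)$. This proves (\ref{eq:conserve}).

\emph{Conclusion.} Apply (\ref{eq:conserve}) with $\sigma=|r\alpha+s\psi(\alpha,\beta)|^p$ and $k=n$. Since $\sigma\circ\Psi_1^{-1}=|r\alpha+s\beta|^p$, we obtain the first assertion. Now apply it with $\sigma=|\psi(\alpha,\beta)-\beta|^p$. Since $\sigma\circ\Psi_t^{-1}=|V_t|^p$, we find that $\norm{v_k}\to\norm{\psi(f,g)-g}$ uniformly in $k$. The second assertion follows, because $\norm{w_n-y}\le\frac1n\sum_{k<n}\norm{v_k}$.
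\end{proof}

By letting $\psi$ degenerate to a step function, we obtain exact components.

\begin{lemma}\label{lm:component}
Let $\B$ be as in Theorem \ref{thm:models}. Let $(f,g,b)$ be a model of $x,y$, and let $A=\{f\ne0\text{ and }\re(g/f)>0\}$. For every $M>0$, there is a component $u$ of $x$ such that
\[
\norm{u}=\norm{\Ind_Af}\qquad\text{and}\qquad\norm{y-Mu}\le\norm{g-M\Ind_Af}.
\]
\end{lemma}

\begin{proof}
Fix a smooth nondecreasing $\chi:\R\to[0,1]$ that is $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. Fix a smooth, compactly supported $\eta:\F\to[0,1]$ that is $1$ on the unit ball. For $m\geq1$, choose $R_m\ge\max\{m,\,2mM\sup|\nabla\eta|\}$, and let
\[
G_m(\xi)=M\,\eta(\xi/R_m)\,\chi(m\re\xi),\qquad
\psi_m(\alpha,\beta)=\beta/m+\alpha\,G_m(\beta/\alpha).
\]
The last term is understood to be $0$ when $\alpha=0$. Since $G_m$ has compact support, $\psi_m$ is smooth away from the origin. Since $\chi$ is nondecreasing, the choice of $R_m$ gives $\re\bigl[(DG_m(\xi)\zeta)\,\overline\zeta\,\bigr]\ge-|\zeta|^2/(2m)$ for all $\xi,\zeta$. So $\psi_m$ is admissible with $c=1/(2m)$. By dominated convergence, $\psi_m(f,g)\to M\Ind_Af$ in norm.

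Apply Lemma \ref{lm:transport} to each $\psi_m$ and diagonalize. By Lemma \ref{lm:ultra}(\ref{ultra:sat}), we obtain $w\in\B$ such that $\norm{w-y}\le\norm{M\Ind_Af-g}$ and $\norm{rx+sw}=\norm{rf+sM\Ind_Af}$ for all $r,s$. Let $u=w/M$. Then $\norm{ru+s(x-u)}=\norm{r\Ind_Af+s(f-\Ind_Af)}$ for all $r,s$. So $u$ is a component of $x$ with the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:models}]
Since every pair has a model, $\B$ obeys Clarkson's law. We verify the overlap law. Suppose $x\not\perp y$, and let $(f,g,b)$ be a model of $x,y$. Then $fg\neq0$. We may multiply $y$ and $g$ by a unimodular scalar, so by Lemma \ref{lm:halfplane} we may assume that $A$ is not null. Let $u_M$ be the component given by Lemma \ref{lm:component}. By Lemma \ref{lm:halfplane}, for small $M$,
\[
\norm{y-Mu_M}\le\norm{g-M\Ind_Af}<\norm{g}=\norm{y},
\]
and for large $M$,
\[
\norm{u_M-y/M}\le\norm{\Ind_Af-g/M}<\norm{\Ind_Af}=\norm{u_M}.
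\]
So the overlap law holds, and Main Theorem \ref{mthm:law} applies.
\end{proof}

\begin{corollary}\label{cor:ultraproduct}
Suppose $p>1$ is not an even integer. For each $i\ge1$, let $\B_i$ be a Banach space such that $\gamma_p(T)\le(1+1/i)\norm{T}$ for all operators $T$ of rank at most two into $\B_i$. Then $\prod_\U\B_i$ is an $L^p$ space.
\end{corollary}

\begin{proof}
Let $x,y$ be represented by $(x_i)$, $(y_i)$. Factor the inclusion of the span of $x_i,y_i$ into $\B_i$ as $b_ia_i$ through an $L^p$ space $L_i$, with $\norm{a_i}\le1$ and $\norm{b_i}\le1+2/i$. The sequences $(a_ix_i)$, $(a_iy_i)$, and $(b_i)$ represent a model of $x,y$ in the $L^p$ space $\prod_\U L_i$. Apply Theorem \ref{thm:models}.
\end{proof}

\begin{proof}[Proof of Main Theorem \ref{mthm:two}]
Condition (\ref{two:Lp}) implies (\ref{two:pave}) because simple functions are dense. It trivially implies (\ref{two:both}), which implies (\ref{two:into}).

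Assume (\ref{two:pave}). Let $x,y\in\B_\U$ be represented by $(x_i)$, $(y_i)$. Choose subspaces $F_i$ as in (\ref{two:pave}) for $x_i$, $y_i$, and $\epsilon=1/i$. Then $\prod_\U F_i$ is an $L^p$ space that is a subspace of $\B_\U$ and contains $x,y$. So the pair $x,y$ obeys both laws in $\prod_\U F_i$, and hence in $\B_\U$. By Main Theorem \ref{mthm:law}, $\B_\U$ is an $L^p$ space. By Lemma \ref{lm:ultra}(\ref{ultra:root}), so is $\B$.

Assume (\ref{two:into}). If $p$ is not an even integer, then (\ref{two:Lp}) follows from Corollary \ref{cor:ultraproduct} and Lemma \ref{lm:ultra}(\ref{ultra:root}). If $p=2$, then $\B$ obeys the parallelogram law, and again (\ref{two:Lp}) follows.

It remains to derive (\ref{two:Lp}) from (\ref{two:both}) when $p\in\{4,6,\ldots\}$. Every operator of rank at most two into $\B^*$ has its range in a subspace $E$ of dimension at most two. The inclusion of $E$ in $\B^*$ is the adjoint of the evaluation map $\B\to E^*$. Apply (\ref{two:both}) to this map and take adjoints. We find that $\B^*$ satisfies (\ref{two:into}) for the exponent $q$. Since $1<q<2$, $\B^*$ is an $L^q$ space. Thus $\B$ is reflexive, and it is an $L^p$ space.
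\end{proof}

The passage from rank two to higher rank is stable, uniformly over all Banach spaces.

\begin{corollary}\label{cor:stable}
Suppose $p>1$ is not an even integer. For every $n$ and $\epsilon>0$, there is a $\delta>0$ with the following property. If $\gamma_p(T)\le(1+\delta)\norm{T}$ for all operators $T$ of rank at most two into $\B$, then any $n$ unit vectors of $\B$ are within $\epsilon$ of a subspace that is $(1+\epsilon)$-isomorphic to some $\ell^p_m$.
\end{corollary}

\begin{proof}
Otherwise, for each $i$, choose a space $\B_i$ and $n$ unit vectors that refute the statement for $\delta=1/i$. By Corollary \ref{cor:ultraproduct}, the resulting $n$ vectors of $\prod_\U\B_i$ are within $\epsilon/2$ of an isometric copy of some $\ell^p_m$. Representatives of a basis of this copy yield a contradiction for $\U$-almost all $i$.
\end{proof}

\begin{proposition}\label{prop:gurarii}
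There is a real Banach space that satisfies conditions (\ref{two:pave}) and (\ref{two:into}) of Main Theorem \ref{mthm:two} for $p=1$ but is not an $L^1$ space.
\end{proposition}

\begin{proof}
Let $\B$ be the Gurari\u{\i} space \cite{Gurarii}. Thus, whenever $E\subseteq F$ are finite-dimensional and $\epsilon>0$, each isometric embedding of $E$ in $\B$ extends to a $(1+\epsilon)$-isomorphic embedding of $F$. Every two-dimensional real space $E$ embeds isometrically in $L^1[0,1]$ \cite{Lindenstrauss}. So $E$ lies in a space $F$ that is $(1+\epsilon)$-isomorphic to some $\ell^1_n$. This gives (\ref{two:pave}) and (\ref{two:into}). However, $\B$ contains the spaces $\ell^\infty_n$ almost isometrically, whereas $L^1$ spaces have cotype $2$.
\end{proof}

\section{A first-order sentence for all Lebesgue spaces}\label{sec:sentence}

We now prove Main Theorem \ref{mthm:sentence}. We first need a law for the exponent $1$. It uses a third vector.

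\begin{lemma}\label{lm:L1}
Let $p=1$. A Banach space $\B$ is an $L^1$ space if and only if all $x,y,z\in\B$ satisfy the following.
\begin{enumerate}
\item\label{L1:add} If $x\perp y$ and $x\perp z$, then $x\perp y+z$.
\item\label{L1:overlap} If $x\not\perp y$, then $\norm{y+su}<\norm{y}-\frac12\norm{su}$ for some component $u$ of $x$ and some scalar $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
In $L^1(\Omega)$, (\ref{L1:add}) follows from Theorem \ref{thm:clarkson}. If $xy\neq0$, then there is a scalar $\lambda\neq0$ for which $A=\{x\ne0\text{ and }|y/x-\lambda|<|\lambda|/5\}$ is not null. With $u=\Ind_Ax$, we have $\norm{y-\lambda u}\le\norm{y}-\frac35\norm{\lambda u}$. This gives (\ref{L1:overlap}).

For the converse, we verify the conditions of Proposition \ref{prop:structure}. Condition (a) is (\ref{L1:add}). If $w\perp x$ and $u$ is a component of $x$, then
\[
\norm{rw+su}\ge\norm{rw+sx}-|s|\norm{x-u}=|r|\norm{w}+|s|\norm{u}.
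\]
So (b) holds. Let $Z$ be the closure of $C(x)+x^\perp$, and let $y\in\B$. By Ekeland's variational principle \cite{Ekeland}, applied to the norm on the complete metric space $y+Z$, there is a $y'\in y+Z$ such that $\norm{y'+z}\ge\norm{y'}-\frac12\norm{z}$ for all $z\in Z$. By (\ref{L1:overlap}), $y'\perp x$. Hence $y\in Z$, and (c) holds.
\end{proof}

\begin{proof}[Proof of Main Theorem \ref{mthm:sentence}]
The language has no symbol for exponentiation, so we let two vectors $e_0,e_1$ carry the exponent. For real $r,s$, abbreviate $\norm{re_0+se_1}$ by $\nu(r,s)$. Let $\operatorname{Exp}(e_0,e_1)$ say that $\nu(0,1)=1$, that $\nu(1,1)>1$, and that for all real $r,s,t$,
\[
\nu(r,s)=\nu(s,r)=\nu(-r,s)\quad\text{and}\quad\nu(\nu(r,s),t)=\nu(r,\nu(s,t)).
\]
Suppose this holds. Then $\nu$ is convex and even in each variable, so it is nondecreasing on $[0,\infty)^2$. By Theorem \ref{thm:bohnenblust}, and since $1<\nu(1,1)\le2$, we have $\nu(r,s)=(|r|^p+|s|^p)^{1/p}$ for some $1\le p<\infty$. For this $p$, the relation $x\perp y$ is expressed by
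\[
\forall r,s\in\F\quad\norm{rx+sy}=\nu(\norm{rx},\norm{sy}).
\]
Hence the overlap law and the laws of Lemma \ref{lm:L1} are first-order in $e_0,e_1$. Put $c=\nu(1,1)=2^{1/p}$. Clarkson's law is first-order as well. It says that
\[
\nu(\norm{x+y},\norm{x-y})-c\,\nu(\norm{x},\norm{y})
\]
is nonnegative if $c^2\le2$ and nonpositive if $c^2\ge2$.

Our sentence says that either the dimension is at most one, or there are $e_0,e_1$ that satisfy $\operatorname{Exp}(e_0,e_1)$ and one of the following.
\begin{itemize}
\item $c<2$, and all pairs obey Clarkson's law and the overlap law.
\item $c=2$, and all triples obey the laws of Lemma \ref{lm:L1}.
\end{itemize}
By Main Theorem \ref{mthm:law} and Lemma \ref{lm:L1}, a Banach space that satisfies this sentence is a Lebesgue space. Conversely, in a Lebesgue space of dimension at least two, any two disjointly supported unit vectors serve as $e_0,e_1$.
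\end{proof}

\section{Metric space results}\label{sec:metric}

Euclidean spaces are classically characterized among metric spaces by four-point properties \cite{Blumenthal}. Main Theorem \ref{mthm:two} yields a counterpart for every $1<p<\infty$. In this section, $\F=\R$.

\begin{theorem}\label{thm:four}
Suppose $1<p<\infty$. A nonempty complete metric space is isometric to an $L^p$ space if and only if every set of at most four of its points lies in a subset that is isometric to an $L^p$ space. The number four cannot be replaced by three.
\end{theorem}

\begin{proof}
Suppose $(M,d)$ has the stated property. Call a subset of $M$ that is isometric to an $L^p$ space a \emph{chart}. Let $a,b\in M$ and $t\in\R$. Any chart that contains $a,b$ contains a point $c$ with $d(a,c)=|t|\,d(a,b)$ and $d(b,c)=|1-t|\,d(a,b)$. This point is unique in $M$, because any two such points lie in a chart with $a,b$, and $L^p$ spaces are strictly convex. Denote it by $[a,b]_t$. Every chart is closed under these operations, and there they are the usual affine combinations.

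Fix $o\in M$. Define $ta=[o,a]_t$, $a+b=2[a,b]_{1/2}$, and $\norm{a}=d(o,a)$. Each normed space axiom, and the identity $d(a,b)=\norm{a-b}$, involves $o$ and at most three other points. So each can be verified in a chart. Thus $M$ is a Banach space. A chart that contains $o$ is a linear subspace and an $L^p$ space. Hence $M$ satisfies condition (\ref{two:pave}) of Main Theorem \ref{mthm:two}, and so it is an $L^p$ space. The converse is trivial.

For the last assertion, let $M$ be the Urysohn space. Every three-point metric space embeds isometrically in $\ell^p_2$. Since $M$ contains all separable metric spaces, and isometries between its finite subsets extend to $M$, any three points of $M$ lie in a copy of $\ell^p_2$. But midpoints in $M$ are not unique, so $M$ is not isometric to an $L^p$ space.
\end{proof}

\section{Conclusion}\label{sec:conc}

We have shown that, for $1<p<\infty$, being an $L^p$ space is a property of pairs of vectors, just as being a Hilbert space is. In particular, the $\Pi^0_2$ bound of \cite{BMM} for these exponents is witnessed by a test that examines two rational vectors at a time, namely condition (\ref{two:pave}) of Main Theorem \ref{mthm:two}.

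One case is left open: \emph{for $p=4,6,8,\ldots$, do the operators of rank two into a space suffice by themselves to determine whether it is an $L^p$ space?} Our proof for these exponents uses operators out of the space instead. The obstacle is Lemma \ref{lm:dense}, which fails because $\D$ is then finite-dimensional. It would also be interesting to have explicit bounds in Corollary \ref{cor:stable}, and to find a law in boundedly many vectors for noncommutative $L^p$ spaces.

\end{document}
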